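\documentclass[a4paper,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsfonts,amsthm,amssymb,mathtools}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\sloc}{\mathrm{sloc}}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}

\begin{document}

\title[Spectral multipliers on free two-step groups]{A sharp $p$-specific spectral multiplier theorem on all free two-step nilpotent groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be the sub-Laplacian on the free two-step nilpotent group with $n$ generators, and let $d=n(n+1)/2$ be its topological dimension. We prove an $L^p$-spectral multiplier theorem of Mikhlin type for $L$ under the sharp condition $s>d|1/p-1/2|$, for every $n$ and all $1<p<\infty$ with $|1/p-1/2|\le 1/(2n-2)$. For even $n\ge4$ this condition is insufficient when $|1/p-1/2|>1/(n+2)$. In particular, for four generators it is sufficient exactly when $3/2\le p\le3$. The proof rests on a restriction type estimate for neighborhoods of the rank varieties of skew-symmetric matrices, which we deduce from the Kakeya maximal theorem by Gaussian elimination.
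\end{abstract}

\maketitle

\section{Introduction}

Let $L$ be a homogeneous sub-Laplacian on a stratified Lie group $G$ of topological dimension $d$ and homogeneous dimension $Q$. For a bounded Borel function $F$, put
\[
\norm{F}_{\sloc,s}:=\sup_{t>0}\norm{\eta F(t\,\cdot\,)}_{L^\infty_s(\R)},
\]
where $0\ne\eta\in C_c^\infty(0,\infty)$ and $L^\infty_s$ is the $L^\infty$-Sobolev space of order $s\ge0$. Given $1<p<\infty$, one would like to know for which $s$
\begin{equation}\label{eq:main}
\norm{F(L)}_{L^p\to L^p}\le C_{p,s}\norm{F}_{\sloc,s}\quad\text{for all }F.
\end{equation}
We write $\theta:=|1/p-1/2|$ throughout. For the Euclidean Laplacian the critical order is $d\theta$.

By the theorem of M.~Christ \cite{Ch} and G.~Mauceri and S.~Meda \cite{MaMe}, and interpolation, $s>Q\theta$ is always sufficient. A.~Martini, D.~Müller and S.~Nicolussi Golo \cite{MMN} proved that $s\ge d\theta$ is always necessary, and asked whether $s>d\theta$ suffices. This is so on Heisenberg type groups by the work of D.~Müller and E.~M.~Stein \cite{MuSt} and W.~Hebisch \cite{He}, and on several further classes of two-step groups \cite{MM13,MM14}. On every two-step group, $Q$ can be replaced by some smaller number \cite{MM16}.

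For $p$ far enough from $2$, the condition $s>d\theta$ is in some cases sufficient even with an $L^2$-Sobolev norm. Results of this kind were obtained for Grushin operators by P.~Chen and E.~M.~Ouhabaz \cite{ChOu} and L.~Niedorf \cite{Ni}, and later for Heisenberg type, Métivier and Heisenberg groups \cite{Ni2,Ni3,MNSS}. In all these settings the order $d/2$ is already known to be critical at $p=1$. Very recently, however, Z.~Yang \cite{Ya} constructed a two-step group on which $s>d\theta$ is insufficient for $p$ near $1$. This leaves the question whether the topological dimension can still govern an interval of exponents around $2$ when it fails to do so near $1$.

We answer this question for the free two-step nilpotent groups $N_{n,2}$, of which all two-step groups are quotients. Thus $G=\R^n\times\Lambda^2\R^n$, $n\ge2$, with product
\[
(x,u)(x',u')=(x+x',u+u'+\tfrac12x\wedge x'),
\]
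and $L=-\sum_{j=1}^nX_j^2$, where $X_j$ is the left-invariant vector field in the direction $e_j$. Every homogeneous sub-Laplacian on $G$ is of this form up to an automorphism. Here $d=n(n+1)/2$ and $Q=n^2$. The sharp theorems cited above cover only $n=2$ and $n=3$. Let $\kappa$ be the largest odd integer smaller than $n$.

\begin{theorem}\label{thm:main}
Let $G=N_{n,2}$, and let $1<p<\infty$ satisfy $|1/p-1/2|\le1/(2\kappa)$. Suppose that $F$ is a bounded Borel function with
\[
\norm{F}_{\sloc,s}<\infty\quad\text{for some }s>d\,|1/p-1/2|.
\]
Then $F(L)$ is bounded on $L^p(G)$, and \eqref{eq:main} holds.
\end{theorem}

The order $d\theta$ is optimal by \cite{MMN}. The range of $p$ is also optimal for $n=4$, and it is optimal up to a factor of two for every even $n$.

\begin{theorem}\label{thm:range}
Let $n\ge4$ be even. If \eqref{eq:main} holds on $N_{n,2}$, then
\[
s\ge\Big(d+\frac{n+2}2\Big)\Big|\frac1p-\frac12\Big|-\frac12 .
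\]
Hence $s>d\theta$ is not sufficient if $\theta>1/(n+2)$. On $N_{4,2}$, it is sufficient if and only if $3/2\le p\le3$.
\end{theorem}

In particular, Theorem~\ref{thm:main} cannot be obtained by interpolation with an estimate at $p=1$. We do not determine the exact range for $n\ge5$, and the proof does not give the order $d\theta$ on quotients of $N_{n,2}$. For $n\ge4$ it uses the recently established Kakeya maximal theorem in dimensions up to $\kappa$, stated as Theorem~\ref{thm:kakeya} below.

The strategy follows the outline of \cite{Ni}: decompose the operator along the frequencies of the center, prove a restriction type estimate, and show that each piece propagates into a set much smaller than a Carnot--Carathéodory ball. On $N_{n,2}$ a central frequency is a skew-symmetric matrix $\mu$. If the multiplier varies at scale $1/T$, then propagation over distances $T^2$ in the center occurs along $\Lambda^2(\ker\mu)$, and these directions turn as $\mu$ moves along a rank variety. We therefore need restriction estimates near these varieties. They have high codimension and contain large linear subspaces, so the theory for elliptic surfaces does not apply.

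The key observation is that the problem is triangular. After pivoting, the $k$-th approximate null vector of $\mu$ is determined by the leading $k\times k$ block of $\mu$, and it imposes a \emph{linear} constraint on column $k+1$. Once $L^2$-norms have been taken in the variables dual to this block, different null vectors give orthogonal functions. Passing from $L^p$ to $L^2$ in the next column is then exactly a Kakeya inequality. Only the last null vector has no further column, and the cost of summing over it trivially matches the dimension of the first layer.

\medskip

Section~\ref{sec:geo} contains the decomposition of the central frequencies and the propagation estimate. The restriction type estimate is proved in Section~\ref{sec:rest}, and the two theorems in Sections~\ref{sec:proof} and~\ref{sec:range}.

\medskip

We close with some notation. Let $m=n(n-1)/2$. The dual of $\Lambda^2\R^n$ is the space of alternating forms, with $\langle\mu,x\wedge y\rangle=\mu(x,y)$. We use coordinates $u_{ij}$, $\mu_{ij}$, $i<j$, and put $|\mu|=\max|\mu_{ij}|$ and $J_\mu x=\mu(x,\cdot)$. For a matrix $M$, let
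\[
(M\cdot\mu)(x,y)=\mu(Mx,y)+\mu(x,My).
\]
We write $f^\mu(x)=\int f(x,u)e^{-i\langle\mu,u\rangle}du$, and $|g|$ for the Carnot--Carathéodory distance of $g$ from the identity. The number $T\ge1$ is always a power of $2$. Constants implicit in $\lesssim$ and $\sim$ never depend on $T$, and $\varepsilon>0$ is arbitrarily small. A smooth function $H$ is called \emph{$T$-regular} if it is supported in $[1/4,4]$ and $|H^{(j)}|\le C_jT^j$ for all $j\ge0$, for a fixed sequence $(C_j)$.

\section{The geometry of the central frequencies}\label{sec:geo}

We first group together those $\mu$ for which the norms $|J_\mu x|+|x|/T$ are equivalent. Property (1) below is the triangular structure mentioned in the introduction.

\begin{proposition}\label{prop:cells}
The cube $\{|\mu|\le5\}$ is a disjoint union of $O((\log2T)^n)$ Borel sets $S$, each of which has the following structure after a permutation of $e_1,\dots,e_n$. There are numbers
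\[
1\ge b_1\ge\dots\ge b_n\ge1/T,\qquad b_{k-1}=b_k\text{ for even }k,
\]
and maps $\nu_k:S\to\Z^{k-1}$, $1\le k\le n$, such that the vectors
\begin{equation}\label{eq:v}
v_k=b_k^{-1}e_k+\sum_{i<k}\nu_{k,i}(\mu)\,v_i
\end{equation}
and their dual basis $\lambda_1,\dots,\lambda_n$ satisfy the following for $\mu\in S$.
\begin{enumerate}
\item $\nu_k$ is a Borel function of $(\mu_{ij})_{i<j\le k}$ alone, and $|\nu_{k,i}|\lesssim b_i/b_k$.
\item $|v_k|\lesssim1/b_k$.
\item $\max_k|\lambda_k(x)|\sim|J_\mu x|+|x|/T$ for all $x\in\R^n$.
\end{enumerate}
\end{proposition}

\begin{proof}
We perform Gaussian elimination with complete pivoting. At stage $l\ge0$ we have vectors $y_k\in e_k+\operatorname{span}(e_1,\dots,e_{2l})$, $k>2l$, which are $\mu$-orthogonal to $e_1,\dots,e_{2l}$. If all $|\mu(y_j,y_k)|\le1/T$, we stop, and put $r=l$ and $x_k=y_k$ for $k>2r$. Otherwise we permute the remaining indices, breaking ties by a fixed rule, so that $\beta_{l+1}:=|\mu(y_{2l+1},y_{2l+2})|$ is the largest of these numbers. We put $x_{2l+1}=y_{2l+1}$ and $x_{2l+2}=y_{2l+2}$, and subtract multiples of these two vectors from the other $y_k$ to make them $\mu$-orthogonal to both. The coefficients have modulus at most $1$. Hence $|x_k|\lesssim1$ and $\beta_{l+1}\le3\beta_l$.

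For $l\le r$, let $b_{2l-1}=b_{2l}$ be the largest power of $2$ not exceeding $\min\{1,\beta_1,\dots,\beta_l\}$, so that $b_{2l}\sim\beta_l$. For $k>2r$, let $b_k=1/T$. The sets $S$ are obtained by fixing the permutation, $r$ and $(b_k)$.

The basis $(x_k)$ is given by a bounded unipotent matrix. In this basis $\mu$ is block diagonal, with $r$ blocks of order two and size $\beta_l$, and one block with entries at most $1/T$. Therefore
\begin{equation}\label{eq:norm}
|J_\mu x|+|x|/T\sim\max_kb_k|c_k|\quad\text{for }x=\textstyle\sum c_kx_k.
\end{equation}
Let $l=\min\{r,\lfloor(k-1)/2\rfloor\}$. Then $x_k$ is the unique vector in $e_k+\operatorname{span}(e_1,\dots,e_{2l})$ which is $\mu$-orthogonal to $e_1,\dots,e_{2l}$. On $S$ it is thus a rational function of $(\mu_{ij})_{i<j\le k}$.

Define $\nu_k$ and $v_k$ recursively by \eqref{eq:v} and
\[
b_k^{-1}(x_k-e_k)=\sum_{i<k}(\nu_{k,i}+t_{k,i})v_i,\qquad\nu_{k,i}\in\Z,\quad0\le t_{k,i}<1.
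\]
Then $x_k/b_k=v_k+\sum_{i<k}t_{k,i}v_i$. This gives (2) by induction, and (3) by \eqref{eq:norm}. The basis $(b_iv_i)$ is also bounded and unipotent, so $|\nu_{k,i}|\lesssim b_i/b_k$. Finally, $\nu_k$ depends only on $x_1,\dots,x_k$, which proves (1).
\end{proof}

The nonempty level sets $S_\nu\subseteq S$ of $\nu=(\nu_1,\dots,\nu_n)$ will be called \emph{cells}. We put
\[
W_k:=(b_1\cdots b_k)^{-1},\qquad W:=W_1\cdots W_n.
\]

Next we estimate kernels. The weight $|J_\mu x|$ below goes back to \cite{He}, and we use the functional calculus of J.~Dixmier and A.~Hulanicki, see \cite{Hu}. The gain in the directions $M\cdot\mu$ comes from the action of $GL(n,\R)$ on $G$ by automorphisms.

\begin{lemma}\label{lem:kernel}
Let $H$ be $T$-regular, and let $K$ be the convolution kernel of $H(L)$. Then $K^\mu=0$ for $|\mu|>4$. There is a constant $C_0=C_0(n)$ such that, for all $N\ge0$ and $|\mu|\le6$,
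\begin{align}
\norm{(1+|J_\mu x|+|x|/T)^NK^\mu}_2&\lesssim_NT^{C_0},\label{eq:kx}\\
\norm{\partial_\sigma^NK^\mu}_2&\lesssim_NT^{N+C_0}.\label{eq:ku}
\end{align}
Here $\partial_\sigma^N$ is the $N$-th derivative in a constant direction $\sigma$, evaluated at a point $\mu$ for which $\sigma=M\cdot\mu+\sigma'/T$ with $|M|+|\sigma'|\lesssim1$. Moreover, if $Y_j$ is the right-invariant vector field in the direction $e_j$, then
\begin{equation}\label{eq:crude}
\int_G(1+|g|)\Big(|K(g)|+\sum_j|Y_jK(g)|\Big)\,dg\lesssim T^{C_0}.
\end{equation}
\end{lemma}

\begin{proof}
At frequency $\mu$, the commutator $[X_i,X_j]$ acts as $i\mu_{ij}$. Hence $L$ acts as an operator bounded below by $|\mu|$, which gives the first assertion.

Consider the automorphisms $(x,u)\mapsto(e^{sM}x,(\Lambda^2e^{sM})u)$. Let them act on functions by composition followed by multiplication with the Jacobian, and let $Z_M$ be the generator of this action. Both $Z_M$ and multiplication by $x_j$ are derivations for convolution, while
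\begin{equation}\label{eq:leibniz}
u_{ij}(f*h)=(u_{ij}f)*h+f*(u_{ij}h)+\tfrac12\big((x_if)*(x_jh)-(x_jf)*(x_ih)\big).
\end{equation}
Assign degree $0$ to $X_j,Y_j$, degree $1$ to $x_j,Z_M$, and degree $2$ to $u_{ij}$. We claim that every product $D$ of these operators of total degree $w$ satisfies
\begin{equation}\label{eq:words}
\norm{DK}_2\lesssim T^{w+1}.
\end{equation}

Let $a$ be the kernel of $e^{-L}$, which is a Schwartz function, and let $E_\tau$ be the convolution exponential of $i\tau a$. Then $E_\tau-\delta$ is a Schwartz function, and convolution with $E_\tau$ on either side is unitary on $L^2$. Let $\mathcal A_w$ be the span of the families
\[
t\mapsto t^j\int a_0*E_{s_1t}*a_1*\dots*E_{s_lt}*a_l\,d\rho(s),
\]
where $0\le j\le w$, the $a_i$ are Schwartz functions, and $\rho$ is a finite measure on $[0,1]^l$. Its members have $L^2$-norm $O((1+|t|)^w)$. The fields $X_j$ and $Y_j$ act on $a_l$ and $a_0$, so they preserve $\mathcal A_w$. For $\partial=x_j$ or $Z_M$, Duhamel's formula gives
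\[
\partial E_\tau=i\tau\int_0^1E_{s\tau}*\partial a*E_{(1-s)\tau}\,ds,
\]
so $\partial\mathcal A_w\subseteq\mathcal A_{w+1}$. Likewise, by \eqref{eq:leibniz},
\[
u_{ij}E_\tau=i\tau\int_0^1\Big(E_{s\tau}*u_{ij}a+\tfrac12x_iE_{s\tau}*x_ja-\tfrac12x_jE_{s\tau}*x_ia\Big)*E_{(1-s)\tau}\,ds,
\]
so $u_{ij}\mathcal A_w\subseteq\mathcal A_{w+2}$. Write $H(\lambda)=e^{-2\lambda}H_0(e^{-\lambda})$. Then
\[
K=\frac1{2\pi}\int\widehat{H_0}(t)\,a*E_t*a\,dt,\qquad|\widehat{H_0}(t)|\lesssim_N(1+|t|/T)^{-N},
\]
and \eqref{eq:words} follows. By the Cauchy--Schwarz inequality with polynomial weights, we obtain \eqref{eq:crude} and
\begin{equation}\label{eq:sup}
\sup_\mu\norm{(DK)^\mu}_2\lesssim T^{w+C_0}.
\end{equation}

We now pass to the variables $(x,\mu)$. Since $X_j-Y_j=i\mu(x,e_j)$, the bound \eqref{eq:sup} gives \eqref{eq:kx}. The operators $\partial_{x_j}=(X_j+Y_j)/2$ and $\mu_{ij}$ have degree $0$. The vector field $V_M=(M\cdot\mu)\cdot\nabla_\mu$ satisfies $V_Mf=\operatorname{div}_x(fMx)-Z_Mf$, so it has degree $1$.

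Let $D_{N,l}$ denote any operator which evaluates the $(N+l)$-th differential in $\mu$ on $M_1\cdot\mu,\dots,M_N\cdot\mu$ and $l$ constant vectors. By the product rule, $D_{N+1,l}$ equals $V_MD_{N,l}$ plus a linear combination of operators $\mu_{ij}D_{N-1,l+1}$. By induction on $N$, the operator $D_{N,l}$ is a linear combination of products of degree at most $N+2l$. At the given point $\mu$, the derivative $\partial_\sigma^N$ is a sum of terms $T^{-l}D_{N-l,l}$. Hence \eqref{eq:ku} follows from \eqref{eq:sup}, uniformly in $M$ and $\sigma'$ by multilinearity.
\end{proof}

The next proposition says that the part of $H(L)$ belonging to one cell propagates into a box of volume $T^mW$.

\begin{proposition}\label{prop:prop}
Let $K$ be as in Lemma~\ref{lem:kernel}. Suppose that $\varphi$ is a function on $\Lambda^2\R^n$ with $\hat\varphi=0$ outside $S_\nu+\{|\mu|\le1/T\}$, and that $\norm{(1+|u|/T)^N\varphi}_2\lesssim_N1$ for all $N$. Then $\psi(x,u):=\int K(x,u-u')\varphi(u')\,du'$ satisfies
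\[
\norm{\psi}_{L^1(G)}\lesssim T^\varepsilon(T^mW)^{1/2}.
\]
\end{proposition}

\begin{proof}
We have $\psi^\mu=\hat\varphi(\mu)K^\mu$. Property (3) of Proposition~\ref{prop:cells} persists on the support of $\hat\varphi$, with the forms $\lambda_k$ of the cell. The forms $\ell_k=\lambda_k/b_k$ are dual to the bounded unipotent basis $(b_kv_k)$, so they are bounded and have determinant $1$. Put $\sigma_{jk}=\lambda_j\wedge\ell_k=b_j\,\ell_j\wedge\ell_k$ and
\[
\varpi(x,u)=1+\sum_k|\lambda_k(x)|+T^{-1}\sum_{j<k}|\langle\sigma_{jk},u\rangle|.
\]
Then $\int_G\varpi^{-2d}\sim W_n\prod_{j<k}(T/b_j)=T^mW$.

Let $\mu$ lie in the support of $\hat\varphi$. By (3) and the Hahn--Banach theorem, $\lambda_j=\mu(\cdot,\alpha)+\beta/T$ with $|\alpha|+|\beta|\lesssim1$. With $Mx=\ell_k(x)\alpha$, this gives
\[
\sigma_{jk}=M\cdot\mu+T^{-1}\beta\wedge\ell_k.
\]
Thus \eqref{eq:ku} applies to $\sigma_{jk}$, and each derivative of $\hat\varphi$ in this direction also costs a factor $T$. Together with \eqref{eq:kx} and Plancherel's theorem, we get $\norm{\varpi^N\psi}_2\lesssim_NT^{C_0}$ for every $N$.

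On the other hand, $\psi$ is obtained by applying the bounded operator $e^LH(L)$ to $\int a(x,u-u')\varphi(u')\,du'$, so $\norm\psi_2\lesssim1$. Hölder's inequality gives $\norm{\varpi^d\psi}_2\lesssim T^{C_0d/N}$. We choose $N$ large and apply the Cauchy--Schwarz inequality.
\end{proof}

\section{Restriction type estimates on the center}\label{sec:rest}

For $f$ on $\R^k$ and $e\in S^{k-1}$, let $f_\delta^*(e)$ be the supremum of the averages of $|f|$ over the $\delta$-neighborhoods of unit segments parallel to $e$.

\begin{theorem}[Kakeya maximal theorem]\label{thm:kakeya}
For $k\ge2$ and $0<\delta<1$,
\[
\norm{f_\delta^*}_{L^k(S^{k-1})}\le C_{k,\varepsilon}\delta^{-\varepsilon}\norm f_{L^k(\R^k)}.
\]
\end{theorem}

For $k=3$, which suffices for $n\le5$, this is proved in \cite{OA1}. In general it follows from the local smoothing theorem in all dimensions \cite{OA2}; see \cite{Wa} for an exposition. Indeed, local smoothing implies the Bochner--Riesz and restriction conjectures, and these imply the Kakeya maximal estimate \cite{Ta,Wo}.

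We use the following consequence. Write $y=(y',y_k)\in\R^{k-1}\times\R$.

\begin{lemma}\label{lem:kakeya}
Let $k\ge1$ and $2\le p<\infty$, and let $\mathcal H$ be a Hilbert space. For $\nu\in\Z^{k-1}$ with $|\nu|\lesssim T$, let $\Phi_\nu\in L^2(\R^k;\mathcal H)$ have Fourier support in $\{|\zeta'|+|\zeta_k+\nu\cdot\zeta'|\lesssim1\}$. If $\theta\le1/(2k)$, then
\[
\Big\|\Big(\sum_\nu|\Phi_\nu|^2\Big)^{1/2}\Big\|_p\lesssim T^\varepsilon\Big(\sum_\nu\norm{\Phi_\nu}_2^p\Big)^{1/p}.
\]
If $k\ge2$ and the last entry of $\nu$ is $O(1)$, then $\theta\le1/(2k-2)$ is sufficient.
\end{lemma}

\begin{proof}
Let $\tau_\nu=\{(y'+y_k\nu,y_k):y\in[0,1]^k\}$. For a fixed Schwartz function $\rho$, we have $\Phi_\nu=\rho_\nu*\Phi_\nu$ with $\rho_\nu(y)=\rho(y'-y_k\nu,y_k)$. Hence
\[
|\Phi_\nu|^2\lesssim|\rho_\nu|*|\Phi_\nu|^2\lesssim\norm{\Phi_\nu}_2^2\int\mathbf 1_{\tau_\nu+z}\,d\pi_\nu(z)
\]
for some probability measures $\pi_\nu$. Let $q=p/2$. By Minkowski's inequality with respect to $\bigotimes\pi_\nu$, it suffices to prove
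\begin{equation}\label{eq:tubes}
\Big\|\sum_\nu c_\nu\mathbf 1_{\tau_\nu+z_\nu}\Big\|_q\lesssim T^\varepsilon\norm c_{\ell^q}
\end{equation}
uniformly in the points $z_\nu$. This is trivial for $k=1$, and for $q=1$. Dividing $y'$ by $T$ turns the $\tau_\nu$ into tubes of width about $1/T$ with $\gtrsim1/T$-separated directions. For $q=k/(k-1)$, the inequality \eqref{eq:tubes} is therefore the dual form of Theorem~\ref{thm:kakeya}. Interpolation gives $1\le q\le k/(k-1)$, that is, $\theta\le1/(2k)$.

For the last assertion we may fix the last entry of $\nu$, and make it zero by a shear. Each $\tau_\nu+z_\nu$ is then the product of a unit interval in $y_{k-1}$ and a tube of the same kind in $\R^{k-1}$. Apply \eqref{eq:tubes} in $\R^{k-1}$ for fixed $y_{k-1}$, and integrate the $q$-th powers.
\end{proof}

Let $\Pi_S$ and $\Pi_\nu$ be the Fourier projections on $L^2(\Lambda^2\R^n)$ onto $S$ and onto its cells $S_\nu$.

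\begin{theorem}\label{thm:rest}
Let $2\le p<\infty$ and $\theta\le1/(2\kappa)$. For each set $S$ of Proposition~\ref{prop:cells} and all $h\in L^2(\Lambda^2\R^n)$,
\[
\norm{\Pi_Sh}_p\lesssim T^\varepsilon\Big(\frac{T^n}W\Big)^\theta\Big(\sum_\nu\norm{\Pi_\nu h}_2^p\Big)^{1/p}.
\]
\end{theorem}

\begin{proof}
Split $u$ into its columns $u^k=(u_{1,k+1},\dots,u_{k,k+1})\in\R^k$, $1\le k<n$. Let $h_{\nu_1\dots\nu_k}$ be the sum of those $\Pi_\nu h$ whose first $k$ labels are $\nu_1,\dots,\nu_k$, and put
\[
I_k=\sum_{\nu_1,\dots,\nu_k}\int\norm{h_{\nu_1\dots\nu_k}}^p_{L^2(du^1\cdots du^k)}\,du^{k+1}\cdots du^{n-1}.
\]
Thus $I_0=\norm{\Pi_Sh}_p^p$. We claim that
\begin{equation}\label{eq:step}
I_{k-1}^{1/p}\lesssim T^\varepsilon W_k^{-\theta}I_k^{1/p},\qquad1\le k<n.
\end{equation}

Fix $\nu_1,\dots,\nu_{k-1}$, and hence $v_1,\dots,v_{k-1}$. Fix also $u^{k+1},\dots,u^{n-1}$. Regard $\Phi_{\nu_k}=h_{\nu_1\dots\nu_k}$ as a function of $u^k$ with values in $\mathcal H=L^2(du^1\cdots du^{k-1})$. The variables $u^1,\dots,u^{k-1}$ are dual to $(\mu_{ij})_{i<j\le k}$, and these entries determine $\nu_k$. By Plancherel's theorem, the vectors $\Phi_{\nu_k}(u^k)$ are therefore orthogonal in $\mathcal H$ for each $u^k$, and
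\[
\norm{h_{\nu_1\dots\nu_{k-1}}}_{\mathcal H}^2=\sum_{\nu_k}\norm{\Phi_{\nu_k}}_{\mathcal H}^2 .
\]

The variable dual to $u^k$ is $\xi=(\mu_{i,k+1})_{i\le k}$. For $i\le k$ we have $v_i\in\R^k$, and Proposition~\ref{prop:cells}\,(3) gives
\[
|\xi\cdot v_i|=|\mu(v_i,e_{k+1})|\lesssim1
\]
on the Fourier support of $\Phi_{\nu_k}$. Substitute $u^k=\sum_{i<k}y_iv_i+y_ke_k/b_k$. This substitution does not depend on $\nu_k$ and has Jacobian $W_k$. If $\zeta$ is dual to $y$, then $\xi\cdot v_i=\zeta_i$ for $i<k$, and $\xi\cdot v_k=\zeta_k+\nu_k\cdot\zeta'$ by \eqref{eq:v}. So the support condition of Lemma~\ref{lem:kakeya} holds.

If $k$ is odd, then $k\le\kappa$. If $k$ is even, then $k-1\le\kappa$ and $|\nu_{k,k-1}|\lesssim b_{k-1}/b_k=1$. The lemma applies in both cases, and the Jacobian contributes $W_k^{1/p-1/2}$. Integrating and summing the $p$-th powers proves \eqref{eq:step}.

It remains to treat $\nu_n$. By Proposition~\ref{prop:cells}\,(1), it takes $\lesssim\prod_{i\le n}(b_i/b_n)\le T^n/W_n$ values. Orthogonality and Hölder's inequality give
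\[
I_{n-1}^{1/p}\lesssim(T^n/W_n)^\theta\Big(\sum_\nu\norm{\Pi_\nu h}_2^p\Big)^{1/p}.
\]
Combining this with \eqref{eq:step} finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

The theorem reduces to the following estimate at a single scale.

\begin{proposition}\label{prop:dyadic}
Let $1<p<\infty$ and $\theta\le1/(2\kappa)$. If $H$ is $T$-regular, then
\[
\norm{H(L)}_{p\to p}\lesssim T^{d\theta+\varepsilon}.
\]
\end{proposition}

The reduction is a Calderón--Zygmund argument of a familiar kind, cf.\ \cite[Proposition I.22]{COSY}. We include it because $s$ may be smaller than $1/2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By duality and the spectral theorem we may assume $p<2$. Interpolating Proposition~\ref{prop:dyadic} with \eqref{eq:crude}, we find $1<q<p$ and $0<s'<s$ such that $\norm{H(L)}_{q\to q}\lesssim T^{s'}$ for all $T$-regular $H$.

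Let $\norm F_{\sloc,s}=1$. Choose $\chi\in C_c^\infty(1/2,2)$ with $\sum_i\chi(2^{-i}\lambda)=1$ for $\lambda>0$. Split each $\chi F(2^i\cdot)$ into its inhomogeneous Littlewood--Paley pieces, and multiply them by a cutoff supported in $[1/4,4]$ and equal to $1$ on $[1/2,2]$. Since $L$ is injective, this gives
\[
F(L)=\sum_{T\ge1}T^{-s}\sum_{i\in\Z}H_{i,T}(2^{-i}L)
\]
with $T$-regular functions $H_{i,T}$. The inner sum has norm $O(1)$ on $L^2$. By the Marcinkiewicz theorem, it suffices to show that its finite partial sums are of weak type $(q,q)$ with norm $O(T^{s'}\log2T)$.

Write $A_i=H_{i,T}(2^{-i}L)$. By homogeneity, $\norm{A_i}_{q\to q}\lesssim T^{s'}$. Let $f=f_0+\sum_{j\ge1}f_j$ be the Calderón--Zygmund decomposition in $L^q$ at height $\alpha$. For $j\ge1$, the $f_j$ have mean zero and disjoint supports contained in balls $B_j$ of radius $\rho_j$, with $\norm{f_j}_q^q\lesssim\alpha^q|B_j|$ and $\sum|B_j|\lesssim\alpha^{-q}\norm f_q^q$. The good part $f_0$ is handled by the $L^2$-bound. By \eqref{eq:crude},
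\[
\norm{A_if_j}_{L^1(G\setminus2B_j)}\lesssim T^{C_0}\min\{2^{i/2}\rho_j,(2^{i/2}\rho_j)^{-1}\}\norm{f_j}_1 .
\]
The pairs $(i,j)$ for which this minimum is at most $T^{-C_0}$ thus contribute a function of $L^1$-norm $\lesssim\alpha\sum|B_j|$ outside $\bigcup2B_j$, which is acceptable.

For each $j$ there remain $O(\log2T)$ indices $i$. Let $g_i$ be the sum of the $f_j$ for which $(i,j)$ is such a pair. Choose $\tilde\chi\in C_c^\infty(0,\infty)$ equal to $1$ on $[1/4,4]$. The inequality $\norm{\sum_i\tilde\chi(2^{-i}L)h_i}_q^q\lesssim\sum_i\norm{h_i}_q^q$ holds for the exponents $1$ and $2$, hence for $q$. It follows that
\[
\Big\|\sum_iA_ig_i\Big\|_q^q\lesssim T^{s'q}\sum_i\norm{g_i}_q^q\lesssim T^{s'q}(\log2T)\norm f_q^q .
\]
Chebyshev's inequality gives the weak type bound.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:dyadic}]
By duality, assume $p\ge2$.

\smallskip
(1) \textit{Localization in the center.} Fix a nonzero Schwartz function $w$ on $\Lambda^2\R^n$ with Fourier support in $\{|\mu|\le1\}$. For an integrable simple function $f$ and $g\in G$, let
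\[
h_g(u)=w(u/T)\,(H(L)f)(g\cdot(0,u)).
\]
Then $\int_G\norm{h_g}_p^p\,dg\sim T^m\norm{H(L)f}_p^p$. By Lemma~\ref{lem:kernel}, $h_g$ has Fourier support in $\{|\mu|\le5\}$, so $h_g=\sum_S\Pi_Sh_g$. There are only $O(T^\varepsilon)$ sets $S$. Since $d=n+m$, Theorem~\ref{thm:rest} reduces the proposition to the estimate
\begin{equation}\label{eq:goal}
\Big(T^{-m}\int_G\sum_\nu\norm{\Pi_\nu h_g}_2^p\,dg\Big)^{1/p}\lesssim T^\varepsilon(T^mW)^\theta\norm f_p
\end{equation}
for each $S$. The map $f\mapsto(\Pi_\nu h_g)_{g,\nu}$ is linear. By the Riesz--Thorin theorem, it suffices to prove \eqref{eq:goal} for $p=2$ and $p=\infty$.

\smallskip
(2) \textit{The $L^2$-estimate.} The cells are disjoint, so $\sum_\nu\norm{\Pi_\nu h_g}_2^2\le\norm{h_g}_2^2$. Now use $\norm{H(L)}_{2\to2}\lesssim1$.

\smallskip
(3) \textit{The $L^\infty$-estimate.} Let $\gamma=\Pi_\nu\gamma$ with $\norm\gamma_2=1$. The function $\varphi(u)=w(-u/T)\overline{\gamma(-u)}$ satisfies the hypotheses of Proposition~\ref{prop:prop}. Let $\psi$ be as there. Since $(0,u)$ is central,
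\[
|\langle h_g,\gamma\rangle|=\Big|\int_Gf(gy^{-1})\psi(y)\,dy\Big|\lesssim T^\varepsilon(T^mW)^{1/2}\norm f_\infty .
\]
Taking the supremum over $\gamma$, $\nu$ and $g$ gives \eqref{eq:goal} for $p=\infty$.
\end{proof}

\section{Proof of Theorem \ref{thm:range}}\label{sec:range}

Let $n=2r+2$. We may assume $p<2$, and take $T$ large. Let $k_t$ be the kernel of $e^{-(1-it)L}$, and put
\[
\mathcal K=\Big(T^{-1}\sum_t|k_t|^2\Big)^{1/2},
\]
where $t$ runs over the integers in $[T,2T]$. As in \cite{Ya}, random signs reduce the problem to this square function.

\smallskip
(1) \textit{Randomization.} Let $P(\lambda)=T^{-1/2}\sum_t\pm e^{it\lambda}$ and $F(\lambda)=e^{-\lambda/2}P(\lambda)$ for $\lambda\ge0$. Bernstein's inequality gives $\norm F_{\sloc,s}\lesssim T^{s+\varepsilon}\norm P_\infty$. The inequalities of Nikolskii and Khintchine give $\mathbb E\norm P_\infty\lesssim T^\varepsilon$. Applying \eqref{eq:main} to the kernel of $e^{-L/2}$ and using Khintchine's inequality again, we obtain
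\begin{equation}\label{eq:upper}
\norm{\mathcal K}_p\lesssim T^{s+\varepsilon}.
\end{equation}

(2) \textit{Test functions.} Suppose that $\mu$ has orthogonal invariant planes with frequencies $\omega_j$, and let $x_{(j)}$ be the components of $x$ in these planes. With $z=1-it$, Mehler's formula (see \cite{MM16}) reads
\begin{equation}\label{eq:mehler}
k_t^\mu(x)=\prod_j\frac{\omega_j}{4\pi\sinh(z\omega_j)}\exp\big(-\tfrac14\omega_j\coth(z\omega_j)|x_{(j)}|^2\big).
\end{equation}
We use the same notation in every even dimension. Split $x=(x',x'')\in\R^{2r}\times\R^2$. Accordingly, write $u=(u',u^\times,u'')\in\Lambda^2\R^{2r}\times\R^{4r}\times\R$, and likewise for $\mu$.

Let $\chi_0,\chi_1,\chi_2$ be nonzero, nonnegative bump functions. We take $\chi_0$ supported close to a form on $\R^{2r}$ with distinct positive frequencies, $\chi_1$ supported in $[1/2,1]$, and $\chi_2$ supported in the unit ball. Let $\mathcal L_j(y)$ be $e^{-y/2}$ times the $j$-th Laguerre polynomial, and let $E(\mu')=\sum_{j=1}^r(2j+1)\omega_j$. Define $\Gamma_t=\alpha_t(x',u')\beta_t(x'',u'')\gamma(u^\times)$ by
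\begin{align*}
\alpha_t^{\mu'}(x')&=\chi_0(\mu')e^{itE(\mu')}\prod_{j=1}^r\mathcal L_j\big(\tfrac12\omega_j|x'_{(j)}|^2\big),\\
\beta_t^{\mu''}(x'')&=\chi_1(T\mu'')\chi_1(|x''|/T)\,k_t^{\mu''}(x''),\qquad
\hat\gamma(\mu^\times)=\chi_2(T\mu^\times/c),
\end{align*}
where $c>0$ is a small constant. On the support of $\beta_t^{\mu''}$ we have $|k_t^{\mu''}|\sim1/T$. Hence $\norm{\Gamma_t}_2^2\lesssim T^{-1-4r}$. We claim that
\begin{equation}\label{eq:pair}
|\langle k_t,\Gamma_t\rangle|\gtrsim T^{-1-4r}.
\end{equation}

Compute the pairing in the variables $(x,\mu)$, first with $k_t^\mu(x)$ replaced by $k_t^{\mu'}(x')k_t^{\mu''}(x'')$. By the Laguerre expansion of \eqref{eq:mehler}, the integral in $x'$ equals $\chi_0(\mu')e^{-E(\mu')}$. The result is thus positive and comparable to $T^{-1}\int\hat\gamma$.

To estimate the error, note that the spectra of $\mu'$ and $\mu''$ are separated. By perturbation theory, a rotation $I+O(c/T)$ makes $\mu$ block diagonal, with blocks $\mu'+O(c^2/T^2)$ and $\mu''+O(c^2/T^2)$. It moves points with $|x|\lesssim T$ by $O(c)$. By \eqref{eq:mehler}, the function $k_t^{\mu'}$ and its derivatives in $x'$ and $\mu'$ are $O(1)$, $O(1)$ and $O(T)$. The corresponding bounds for $k_t^{\mu''}$ are $O(1/T)$, $O(1/T)$ and $O(T)$. The replacement therefore changes $k_t^\mu(x)$ by $O(c/T)$ for $|x'|\le T$, and the region $|x'|>T$ is negligible. The total error is $O(c)\,T^{-1}\int\hat\gamma$, which proves \eqref{eq:pair} for small $c$.

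\smallskip
(3) \textit{Size of the test functions.} Put $\tau=t/T$, $y=x''/T$ and $\xi=T\mu''$. By \eqref{eq:mehler}, $\beta_t$ is $T^{-2}$ times an oscillatory integral in $\xi\in[1/2,1]$, with a uniformly smooth amplitude and phase
\[
T\big(\xi u''/T^2-\tfrac14|y|^2\,\xi\cot(\tau\xi)\big).
\]
The first two derivatives of $\xi\cot(\tau\xi)$ are negative there. Hence $|\beta_t|\lesssim T^{-5/2}$, and $\beta_t$ is rapidly decreasing unless $|u''|\sim T^2$.

Similarly, $\alpha_t$ is rapidly decreasing unless $|u'|\sim T$. The map $\nabla E$ is $O(2r)$-equivariant, and its values have the distinct frequencies $3,5,\dots,2r+1$. It thus maps the orbit of $\mu'$, of dimension $2r(r-1)$, locally diffeomorphically onto another orbit. So the level sets of $E$ have at least $2r(r-1)$ nonvanishing principal curvatures. By the coarea formula, $\alpha_t$ is the $t$-th Fourier coefficient of an integral over these level sets. Parseval's identity and the decay of Fourier transforms of surface measures \cite[Chapter VIII]{St} give $\sum_t|\alpha_t|^2\lesssim T^{-2r(r-1)}$ for $|u'|\sim T$.

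Finally, $|\gamma|\lesssim_NT^{-4r}(1+|u^\times|/T)^{-N}$. Thus $\Gamma_t$ has $L^1$-norm $O(T^{-N})$ outside
\[
B=\{(x,u):|u'|\sim T,\ |u^\times|\le T^{1+\varepsilon},\ |u''|\sim T^2\},
\]
and $\Gamma=(T^{-1}\sum_t|\Gamma_t|^2)^{1/2}$ is $O(T^{-(r^2+3r+3)})$ on $B$. Since $|k_t|\lesssim1$, the bound \eqref{eq:pair} and Hölder's inequality yield
\[
T^{-1-4r}\lesssim\int_B\mathcal K\,\Gamma\le\norm{\mathcal K}_{L^p(B)}\norm\Gamma_2^{1-2\theta}\norm\Gamma_{L^\infty(B)}^{2\theta}.
\]
Consequently $\norm{\mathcal K}_{L^p(B)}\gtrsim T^{-(1+4r)/p+2(r^2+3r+3)\theta}$.

\smallskip
(4) \textit{Rotations.} The function $\mathcal K$ is invariant under $O(n)$. On $B$, the direction of $u$ is within $O(T^{\varepsilon-1})$ of $\pm e_{n-1}\wedge e_n$, whose orbit has dimension $4r$. So $B$ has $\gtrsim T^{4r(1-\varepsilon)}$ pairwise disjoint rotated copies. Comparing with \eqref{eq:upper} and letting $\varepsilon\to0$, we obtain
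\[
s\ge2(r^2+3r+3)\theta-1/p=(2r^2+6r+5)\theta-1/2 .
\]
Since $d=2r^2+5r+3$ and $r+2=(n+2)/2$, this is the asserted bound. It exceeds $d\theta$ exactly when $\theta>1/(n+2)$. For $n=4$ we have $1/(n+2)=1/(2\kappa)=1/6$, so the last assertion follows from Theorem~\ref{thm:main}.\qed

\end{document}
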